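# The inviscid limit to BV solutions and global stability of Riemann patterns for the isentropic Navier–Stokes equations with constant viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the one-dimensional isentropic Navier–Stokes equations with constant viscosity converge, as the viscosity vanishes, to the entropy solution of the Euler equations whenever the limiting data are small in BV. This was known only for viscosities that grow with the density. We also prove that a Riemann pattern with weak shocks attracts every strong solution with the same far fields. The admissible shock strength does not depend on the solution.

## 1. Introduction

In mass coordinates the equations are
$$v_t-u_x=0,\qquad u_t+p(v)_x=\nu(\kappa(v)u_x)_x,\qquad p(v)=v^{-\gamma},\quad \kappa(v)=\frac{\mu(1/v)}{v},\tag{1}$$
with $\gamma>1$. The main case is $\mu\equiv1$. We allow any smooth $\mu>0$ on $(0,\infty)$ such that, for some $0\le\alpha\le\gamma$,
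$$\mu(\rho)\le C\quad(\rho\le1),\qquad \mu(\rho)\asymp\rho^\alpha\quad(\rho\ge1).\tag{2}$$

Let $\underline U(x)$ be smooth and equal to constant states $U_\pm$ near $\pm\infty$. A *strong solution* on $[0,T]$ is a solution $U=(v,u)$ with $U-\underline U\in C([0,T];H^1)$, $u_x\in L^2(0,T;H^1)$ and $\inf v>0$.

If $\mu(\rho)\ge c\rho^{\alpha'}$ near $0$ for some $\alpha'<1/2$, then every datum in $\underline U+H^1$ with $\inf v_0>0$ generates a global strong solution [MV]. This includes $\mu\equiv1$. For more degenerate $\mu$, our results apply to the strong solutions that exist.

Put $K'=\kappa$, $Q(v)=v^{1-\gamma}/(\gamma-1)$, and $F(v|\bar v)=F(v)-F(\bar v)-F'(\bar v)(v-\bar v)$ for any $F$. The relative entropy and the effective velocity are
$$\eta\big((v,u)|(\bar v,\bar u)\big)=Q(v|\bar v)+\tfrac12(u-\bar u)^2,\qquad h=u-\nu K(v)_x.$$

### Previous results

**Inviscid limit.** Glimm [Gl] constructed small BV solutions of the Euler system, which is (1) with $\nu=0$. Bianchini and Bressan [BB] obtained them as limits for artificial viscosity.

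For $\mu\equiv1$, Chen and Perepelitsa [CP] proved subsequential convergence to a finite-energy entropy solution. They did not identify it with Glimm's solution. Special wave patterns are treated in, for example, [HL, LWW].

Kang and Vasseur [KV1, KV2] proved stability of a weak shock uniformly in $\nu$ for $\mu=\rho^\alpha$ with $0<\alpha\le\gamma\le\alpha+1$. See [KV3] for two shocks and [EEKO] for an isothermal shock.

The best result for BV data is due to Chen, Kang and Vasseur [CKV]. It assumes $\mu\asymp1+\rho^\alpha$ with $\gamma-1\le\alpha\le\gamma$, and $\alpha=\gamma-1$ if $\gamma\le5/3$. Constant viscosity is therefore excluded for every $\gamma>1$.

**Large time.** Matsumura and Nishihara proved stability of viscous shocks under small perturbations [MN1], and of rarefactions under small and then large perturbations [MN2, MN3]. Composite waves containing shocks are stable under small perturbations [KVW, HKK].

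For $\mu\equiv1$, Zhang and Zhao [ZZ] recently treated large perturbations of a single shock and announced extensions to composite waves. Their bound on the shock strength depends on the size of the perturbation, so it does not show that any fixed shock attracts all data.

### New results

Assume (2) throughout.

**Theorem 1.** For each state $U_*$ with $v_*>0$ there is $\varepsilon_0>0$ with the following property. Let $U^0-U_*\in L^1$ and $\mathrm{TV}(U^0)\le\varepsilon_0$, and let $U$ be the BV entropy solution with datum $U^0$. Let $U^\nu$ be strong solutions of (1) on $[0,T]$, with far fields $U_*$, such that
$$\int\eta(U^\nu(0)|U^0)\,dx+\nu^2\int|K(v^\nu(0))_x|^2dx\to0\qquad(\nu\to0).\tag{3}$$
Then $U^\nu\to U$ in $L^1_{\rm loc}([0,T]\times\mathbb R)$, and for every $R$,
$$\sup_{t\le T}\int_{-R}^R\eta\big((v^\nu,h^\nu)(t)\,|\,U(t)\big)\,dx\to0 .$$

Mollifying $U^0$ at scale $\sqrt\nu$ gives data satisfying (3). The data $U^\nu(0)$ need not be bounded uniformly in $L^\infty$ or BV.

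**Theorem 2.** Let $\nu=1$ and let $J_0\subset(0,\infty)$ be a compact interval. There is $\varepsilon_0=\varepsilon_0(\gamma,\mu,J_0)>0$ with the following property. Suppose the Riemann solution joining $U_-$ to $U_+$ has middle state $U_m$, that $v_\pm,v_m\in J_0$, and that each of its shocks has pressure jump at most $\varepsilon_0$. Then **every** global strong solution with far fields $U_\pm$ satisfies
$$\lim_{t\to\infty}\sup_x|U(t,x)-W_1(t,x)-W_2(t,x)+U_m|=0 .$$
Here $W_i$ is either the centered $i$-rarefaction (possibly trivial) or the viscous $i$-shock profile evaluated at $x-\sigma_it-X_i(t)$. The shifts are $C^1$, with $\dot X_i\in L^2(0,\infty)$ and $\dot X_i\to0$.

Theorem 2 covers all wave combinations without vacuum, with rarefactions of any strength. Neither theorem treats strong shocks.

### Method and credit

The starting point is an identity of Jiu, Wang and Xin [JWX, proof of Lemma 3.1, Step 3], designed for rarefactions that touch the vacuum. They write the Bresch–Desjardins dissipation [BD] relative to a wave as an exact square, and move the cross terms onto derivatives of the wave. No bound on the density is needed. Lemma 3 is a weighted form of this identity. It lets us handle the near-vacuum region at constant viscosity.

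Weights, shifts and a cubic Poincaré inequality come from [KV1–KV3]. We give a short proof of such an inequality, and use a Sobolev inequality with a superlinear shift to control large densities. Shifted front tracking with a Glimm-type weight comes from [CKrV, CKV]; we use a simpler version.

Besides classical facts about elementary waves, we use two results.

* **Interaction estimate** [Gl, Br]. Suppose two small approaching waves of sizes $b',b''$ interact. In each family, the outgoing signed size equals the sum of the incoming signed sizes up to $O(|b'b''|)$. Size may be measured by the jump of $u$ or of $p$.
* **Uniqueness** [BG]. An $L^1$-continuous weak solution of the Euler system with $U(t)-U_*\in L^1$, uniformly small total variation, and $(Q(v)+u^2/2)_t+(pu)_x\le0$ is determined by its initial datum.

## 2. Pointwise estimates and the dissipation identity

In Sections 2–4 we take $\nu=1$, so that
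$$v_t-h_x=K(v)_{xx},\qquad h_t+p(v)_x=0.$$
Fix $J=[j_0,j_1]\subset(0,\infty)$ and $v_*\in J$. Constants $c,C>0$ depend only on $\gamma,\mu,J$. Set
$$\lambda=\sqrt{-p'(v_*)},\quad \beta=\frac{p''(v_*)}{2\lambda^5},\quad s=\frac{2(\gamma-1)}{\gamma+\alpha}\in(0,2),\quad n=\frac4s,\quad G'=-\sqrt{-p'\kappa}.$$
Given $(v,h)$ and $(\bar v,\bar h)$ with $\bar v\in J$, write
$$\phi=v-\bar v,\quad \psi=h-\bar h,\quad w=p(v)-p(\bar v),\quad k=K(v)-K(\bar v),\quad g=G(v)-G(\bar v),$$
$$f=\lambda\kappa(v_*)^{-1/2}g,\quad \hat f=\min(|f|,1),\quad q=Q(v|\bar v),\quad P=p(v|\bar v),\quad \eta=q+\tfrac12\psi^2,\quad \tau=v\mathbf 1_{v>2j_1}.$$

There are three ranges of $v$.

* *Middle*, $j_0/2\le v\le2j_1$. Here $|w|\asymp|k|\asymp|f|\asymp|\phi|$ and $q\asymp P\asymp\phi^2$.
* *Dense*, $v<j_0/2$. Here $|\phi|\asymp1$, $w\asymp P\asymp v^{-\gamma}$, $q\asymp v^{1-\gamma}$, $f^2\asymp v^{-\gamma-\alpha}$ and $|k|\le CP$.
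* *Dilute*, $v>2j_1$. Here $|w|\asymp|f|\asymp1$, $\phi\asymp q\asymp P\asymp v$ and $|k|\le CP$.

Checking each range gives
$$\begin{gathered}-Cq^{1/2}\le\phi\le C(q^{1/2}+q),\qquad \min(f^2,|f|^s)+\tau\le Cq,\\ q+P\le C(f^2+\tau),\qquad |w|\le C(\hat f+P).\end{gathered}\tag{4}$$
For $v_1,v_2\in J$ we have the identity
$$Q(v|v_2)=Q(v|v_1)+(p(v_2)-p(v_1))(v-v_1)+Q(v_1|v_2),\tag{5}$$
and hence
$$\eta(U|U_2)\le C\big(\eta(U|U_1)+|U_1-U_2|^2\big).\tag{6}$$

Let $\sigma\in\sqrt{-p'(J)}$ and $d=|\bar v-v_*|+|\sigma-\lambda|$. For all $v>0$ and all $\psi$,
$$\begin{gathered}|w-f|\le C(d|f|+f^2),\qquad |\phi+f/\lambda^2|\le C(d|f|+f^2+\tau),\\ |q-f^2/(2\lambda^2)|+|P-\beta\lambda f^2|\le C(df^2+|f|^3+\tau),\end{gathered}\tag{7}$$
$$w\psi-\sigma\eta\le-\tfrac\sigma2(\psi-w/\sigma)^2-c\tau+\tfrac23\beta f^3+C(df^2+f^4),\tag{8}$$
$$w\psi-\sigma\eta\le C\eta^{1/2}(d|f|+f^2).\tag{9}$$
In the middle range these follow from Taylor's formula, using
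$$w\psi-\sigma\eta=-\frac\sigma2\Big(\psi-\frac w\sigma\Big)^2+\frac{w^2}{2\sigma}-\sigma q,\qquad q=\frac{w^2}{2|p'(\bar v)|}-\frac{p''(\bar v)w^3}{3|p'(\bar v)|^3}+O(w^4).$$
In the other two ranges they follow from (4), $|f|\ge c$ and $|w|\le Cf^2$.

**Lemma 3.** Let $\bar v(x)\in J$ and $a(x)\in[1,2]$ be smooth with bounded derivatives. Let $\phi\in H^1$ and $\inf v>0$. Then
$$\int(aw)_xk_x\le-\int g_x^2+C\int\big(|\bar v_{xx}|+\bar v_x^2+a_x^2+|a_{xx}|\big)P+C\int|a_{xx}|f^2.$$

*Proof.* Define
$$F(v,\bar v)=\kappa(\bar v)w+p'(\bar v)k+2G'(\bar v)g,\qquad H(v,\bar v)=\int_{\bar v}^v(p(z)-p(\bar v))\kappa(z)\,dz.$$
Since $p'\kappa+G'^2=0$, differentiation gives
$$w_xk_x=-g_x^2-\bar v_x\partial_xF+\bar v_x^2F_{\bar v},\qquad wk_x=\partial_xH+\big(p'(\bar v)k-\kappa(\bar v)w\big)\bar v_x,$$
where $F_{\bar v}=\kappa'(\bar v)w+p''(\bar v)k+2G''(\bar v)g$. Therefore
$$\int(aw)_xk_x=\int\Big[-ag_x^2+(a\bar v_x)_xF+a\bar v_x^2F_{\bar v}-a_{xx}H+a_x\bar v_x\big(p'(\bar v)k-\kappa(\bar v)w\big)\Big].$$
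The functions $F$, $F_{\bar v}$, $p'(\bar v)k-\kappa(\bar v)w$ and $H$ vanish to second order at $v=\bar v$. Outside the middle range, $|w|+|k|+|g|\le CP$. So the first three are $O(P)$ everywhere. Finally, $|H|\le Cv^{-\gamma-\alpha}\le Cf^2$ in the dense range and $|H|\le C|k|\le CP$ in the dilute range. ∎

**Shock profiles.** "Ahead" of a wave means to its right for the second family and to its left for the first. A shock has volumes $v^{\rm b}<v^{\rm a}$ behind and ahead. Its strength is $\epsilon=p(v^{\rm b})-p(v^{\rm a})$, and its speed satisfies $\sigma^2=\epsilon/(v^{\rm a}-v^{\rm b})$.

Write its viscous profile as $p(V)=p(v^{\rm b})-\epsilon y$, with $y(0)=\frac12$. The effective velocity of the profile is $u^{\rm b}-\epsilon y/\sigma$, and
$$y'=\frac{|p'(V)|}{\sigma\kappa(V)}\Big(y-\frac{V-v^{\rm b}}{v^{\rm a}-v^{\rm b}}\Big).$$
Thus $\sigma y'>0$, and $y$ tends exponentially to $0$ behind the shock and to $1$ ahead. Suppose $v^{\rm a},v^{\rm b}\in J$ lie within $\delta^2$ of $v_*$. The error formula for linear interpolation of $p^{-1}$, and differentiation of the equation, give
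$$|y'|=\frac{\beta\lambda^2}{\kappa(v_*)}\,\epsilon\,y(1-y)\,(1+O(\delta^2)),\qquad |y''|\le C\epsilon|y'|.\tag{10}$$

## 3. An inequality for one shock layer

In this section, functions are defined on $0<y<1$, $\langle\cdot\rangle$ is the integral, and $\|\cdot\|_r$ is the $L^r(0,1)$ norm. Put $\mathcal D(W)=\langle y(1-y)W'^2\rangle$.

**Lemma 4.** Let $W$ be absolutely continuous on $[0,1]$, and let $Y=\langle W^2+2W\rangle$. Then
$$\|W-\langle W\rangle\|_2\le\big\langle\sqrt{y(1-y)}\,|W'|\big\rangle,\tag{11}$$
$$\tfrac54\|W\|_2^2+\tfrac23\langle W^3\rangle\le\tfrac{19}{20}\mathcal D(W)+C(1+\|W\|_2^2)Y^2.\tag{12}$$

*Proof.* We have $W(y)-\langle W\rangle=\int_0^1(\mathbf 1_{z<y}-1+z)W'(z)\,dz$. The kernel has $L^2_y$ norm $\sqrt{z(1-z)}$, so Minkowski's inequality gives (11). Also,
$$\|W-\langle W\rangle\|_2^2=\iint_{z<y}(W(y)-W(z))^2\le\iint_{z<y}(y-z)\int_z^yW'^2=\tfrac12\mathcal D(W).$$
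Apply (11) to $(1+W)^2$, and note that $\|1+W\|_2=\sqrt{1+Y}\le1+|Y|/2$. This gives
$$\begin{aligned}\langle W^3\rangle+2\langle W^2\rangle&=\langle W\rangle Y+\big\langle(W-\langle W\rangle)(1+W)^2\big\rangle\\&\le|Y|\|W\|_2+\sqrt2\,\mathcal D(W)+|Y|\|W\|_2\mathcal D(W)^{1/2}.\end{aligned}$$
Multiply by $\frac23$, and use $\frac{2\sqrt2}3<\frac{19}{20}$ and Young's inequality. ∎

Now let $v,\bar v,\psi,a$ be functions of $y$, with $\bar v\in J$ and $|a-1|\le2\delta$. Assume that $f$ is absolutely continuous on $[0,1]$ and that $\mathcal D(f)$ and $e=\langle\eta\rangle$ are finite. Define
$$B=\frac1\delta\langle w\psi-\sigma\eta\rangle+\Big\langle\frac{a\sigma P}{|p'(\bar v)|}\Big\rangle,\qquad Z=\frac e\delta-\Big\langle a\Big(\phi-\frac\psi\sigma\Big)\Big\rangle .$$
By (4), for small $\delta$,
$$Z\ge e/\delta-C(e^{1/2}+e)\ge-C\delta.\tag{13}$$

Several shocks will share the dissipation, so we localize it. Let $\Omega\subset(0,1)$ be an interval containing $\frac12$, and put
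$$\iota=1-|\Omega|,\qquad \mathcal D_\Omega=\int_\Omega y(1-y)f'^2,\qquad \mathcal T=\iota^{1/2}\mathcal D(f),\qquad \mathcal R=(1+e^{1/2}/\delta)\mathcal T.$$

**Proposition 5.** There are $c,M>0$ such that, for all small $\delta$, the condition $\|d\|_4\le\delta^2$ implies
$$B+c(e+\|f\|_2^2)\le\tfrac{24}{25}\beta\,\mathcal D_\Omega+M(Z^2+|Z|^n+\mathcal R).$$

*Proof.* All constants below are independent of $\delta$. Let $\mathcal N=\|f\|_2^2+\mathcal D_\Omega+\mathcal T$.

*Step 1: a bound for perturbations of any size.* Applying (11) to $f^2$ gives
$$\|f\|_4^2\le\|f\|_2^2+2\|f\|_2\mathcal D_\Omega^{1/2}+2\|f\|_4\mathcal T^{1/2}.$$
Hence
$$\|f\|_4^2\le C(\|f\|_2\mathcal N^{1/2}+\mathcal T)\le C\mathcal N.\tag{14}$$
By (4) and Hölder's inequality on $\{|f|>1\}$,
$$\|f\|_2^2\le C\big(e+e^\vartheta\|f\|_4^{4(1-\vartheta)}\big),\qquad \vartheta=\frac2{4-s}.$$
Insert this in the square of (14). Young's inequality yields
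$$\|f\|_4^2\le Ce^{1/2}(\mathcal N^{1/2}+\mathcal N^{1-1/n})+C\mathcal T.$$

Put $\Sigma=(1+e^{1/2}/\delta)\|f\|_4^2+e$ and $\zeta=\delta+e/\delta\ge2e^{1/2}$. By (9) and (4), $B\le C\Sigma$. The preceding estimate gives
$$\Sigma\le C\zeta(\mathcal N^{1/2}+\mathcal N^{1-1/n})+C\mathcal R+\zeta^2.$$
Since $\mathcal N\le\Sigma+\mathcal D_\Omega+\mathcal R$, Young's inequality gives
$$\max(B,0)+e+\|f\|_2^2\le\tfrac12\beta\mathcal D_\Omega+C(\zeta^2+\zeta^n+\mathcal R).\tag{15}$$

*Step 2: reduction.* Choose $\Lambda\ge1$ so large that, by (13), $e\ge\Lambda\delta^2$ implies $Z\ge e/(2\delta)\ge\zeta/4$. In that case (15) proves the proposition.

Otherwise $\zeta^2+\zeta^n\le C\delta^2$ and $\mathcal R\le C\mathcal T$. Then (15) again suffices if $\mathcal D_\Omega+\mathcal T\ge\Lambda'\delta^2$, with $\Lambda'$ a large constant. In the remaining case, (15) shows that
$$e+\mathcal N\le C\delta^2.\tag{16}$$

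*Step 3: expansion under (16).* Let $\Gamma=\|\psi-w/\sigma\|_2^2+\langle\tau\rangle$. From (7), (8) and (14),
$$B\le\beta\|f\|_2^2+\frac{2\beta}{3\delta}\langle f^3\rangle-\Big(\frac c\delta-C\Big)\Gamma+C\delta\mathcal N.\tag{17}$$
Put $A=\Gamma^{1/2}+\delta\mathcal N^{1/2}$. By (4), (7) and (16),
$$\|\psi-f/\lambda\|_2\le CA,\qquad \|\psi+f/\lambda\|_2\le C\delta,\qquad \langle\tau\rangle\le C\delta\,\Gamma^{1/2}.$$
Using (7) again, we obtain
$$e=\lambda^{-2}\|f\|_2^2+O(\delta A),\qquad \langle a(\phi-\psi/\sigma)\rangle=-2\lambda^{-2}\langle f\rangle+O(A).$$
Consequently
$$\big|\delta^{-1}\|f\|_2^2+2\langle f\rangle\big|\le C(|Z|+A).\tag{18}$$
The bound on $\psi-f/\lambda$ and (4) also give $e\le C(\mathcal N+\Gamma)$.

Let $\tilde f$ equal $f$ on $\Omega$, extended continuously by constants. If $y_0\le\frac12$ is the left endpoint of $\Omega$, then $|f(y)-f(y_0)|^2\le2\mathcal D(f)\log(y_0/y)$ for $y<y_0$. The right endpoint is symmetric. Thus $\|f-\tilde f\|_4^4\le8\mathcal T^2$.

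Apply (12) to $W=\tilde f/\delta$, which satisfies $\|W\|_2\le C$. Replace $\tilde f$ by $f$, using (14), (16) and (18). The result is
$$\tfrac54\|f\|_2^2+\frac2{3\delta}\langle f^3\rangle\le\tfrac{19}{20}\mathcal D_\Omega+C\big(Z^2+A^2+(\mathcal N\mathcal T)^{1/2}\big).$$
Together with (17), for small $\delta$, this gives
$$B+\tfrac14\beta\|f\|_2^2+\Gamma\le\tfrac{19}{20}\beta\mathcal D_\Omega+C\big(Z^2+\delta\mathcal N+(\mathcal N\mathcal T)^{1/2}\big).$$
Add a small multiple of $e\le C(\mathcal N+\Gamma)$ and apply Young's inequality to the last term. ∎

## 4. Stability of a general wave pattern

Consider finitely many shocks $(\epsilon_j,\sigma_j,y_j)$ at positions $x_j(t)=\sigma_jt+X_j(t)$. From now on $y_j$ is evaluated at $x-x_j(t)$. We superpose pressures, and define
$$\bar p=p(\bar v)=\pi-\sum\epsilon_jy_j,\qquad \bar h=\varpi-\sum\frac{\epsilon_j}{\sigma_j}y_j,\qquad a=a_0+\frac1\delta\sum\epsilon_jy_j.\tag{19}$$

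The background $(\pi,\varpi)(t,x)$ is smooth, has derivatives decaying exponentially in $x$, and satisfies $\pi_t\le0$. We assume that $\bar v\in J$ for all shock positions, and that $\bar U=(\bar v,\bar h)$ has the far fields of a given strong solution. We also assume that $a_0\in[1,1+\delta]$ is constant, that $\sum\epsilon_j\le\delta^2$, and that the end volumes of all shocks lie in $J$ within $\delta^2$ of $v_*$.

Set
$$E=\int a\eta\,dx,\qquad D=\int g_x^2\,dx,\qquad \langle F\rangle_j=\int F|y_j'|\,dx,\qquad \Xi=-\pi_t+\sum\epsilon_j|y_j'|,$$
$$R_1=\frac{\pi_t+\sum\epsilon_j\sigma_jy_j'}{p'(\bar v)}-\bar h_x-K(\bar v)_{xx},\qquad R_2=\varpi_t+\pi_x.$$
Then
$$\bar v_t-\bar h_x-K(\bar v)_{xx}=R_1+\sum\frac{\epsilon_j\dot X_jy_j'}{p'(\bar v)},\qquad \bar h_t+\bar p_x=R_2+\sum\frac{\epsilon_j\dot X_jy_j'}{\sigma_j}.\tag{20}$$

Move the shocks according to
$$\dot X_j=\operatorname{sgn}(\sigma_j)(M+1)Z_j(1+|Z_j|^{n-2}),\qquad Z_j=\big\langle\eta/\delta-a(\phi-\psi/\sigma_j)\big\rangle_j.\tag{21}$$
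For a fixed strong solution on $[0,T]$, the right side is bounded, continuous in $t$, and locally Lipschitz in the positions. So (21) has a $C^1$ solution on $[0,T]$. By (13), for small $\delta$,
$$\operatorname{sgn}(\sigma_j)\,\dot x_j\ge|\sigma_j|/2.\tag{22}$$

**Proposition 6.** For each small $\delta$ there is $c_\delta>0$ with the following property. Suppose that at a given time, for some $\theta\ge0$ with $\theta(1+E^2)\le c_\delta$:

* (H1) $\langle d_j^4\rangle_j^{1/4}\le\delta^2$ for all $j$, where $d_j=|\bar v-v_*|+\big||\sigma_j|-\lambda\big|$;
* (H2) there are disjoint intervals $I_j\ni x_j$ with $\sum\iota_j^{1/2}\le\theta$, where $\iota_j=\int_{\mathbb R\setminus I_j}|y_j'|$;
* (H3) $|R_1|+|\bar v_{xx}|+\bar v_x^2\le\delta\,\Xi+\theta$ pointwise.

Then
$$E'+c\,\mathcal G\le C\Big(\int\hat f|R_1|+E^{1/2}\|R_2\|_{L^2}+\theta E\Big),\tag{23}$$
where
$$\mathcal G=D+\int\Xi P+\sum\epsilon_j\big(\langle\eta\rangle_j+Z_j^2+|Z_j|^n\big).$$

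*Proof.* We have $\eta_t=-w\phi_t-P\bar v_t+\psi\psi_t$ and $w-P=p'(\bar v)\phi$. Use (20) and integrate by parts. This is legitimate because $\phi_t,\psi_t\in C_tL^2$ and $w,\ \psi+k_x\in C_tH^1$. We obtain
$$E'=\sum\epsilon_j\big(B_j-\operatorname{sgn}(\sigma_j)\dot X_jZ_j\big)+\int\frac{a\pi_tP}{|p'(\bar v)|}+\int(aw)_xk_x+\int a(wR_1-\psi R_2).$$
Here $B_j$ and $Z_j$ are the functionals of Section 3 in the variable $y_j$, with $(\sigma,\psi)$ replaced by $(|\sigma_j|,\operatorname{sgn}(\sigma_j)\psi)$.

Apply Proposition 5 with $\Omega_j=y_j(I_j)$. By (10) and the disjointness of the $I_j$,
$$\sum\epsilon_j\beta\mathcal D_{\Omega_j}\le(1+C\delta^2)D,\qquad \sum\epsilon_j\mathcal R_j\le C\delta^{-1}\theta(1+E^{1/2})D.$$
The shifts contribute $-(M+1)\sum\epsilon_j(Z_j^2+|Z_j|^n)$.

By (10), $a_x^2+|a_{xx}|\le C\delta\sum\epsilon_j|y_j'|$. So Lemma 3, (4) and (H3) give
$$\int(aw)_xk_x+\int awR_1\le-D+C\delta\int\Xi P+C\delta\sum\epsilon_j\langle f^2\rangle_j+C\theta\int P+C\int\hat f|R_1|.$$
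The terms with a factor $\delta$ are absorbed, because $\pi_t\le0$ and $P\le C(f^2+\eta)$.

Finally, the set $\{|f|>1\}$ has measure at most $CE$, so $|f|\le1+C(ED)^{1/2}$. Hence $\int P\le C(E+E^2D)$. For small $\delta$ and $c_\delta$, the total coefficient of $D$ is at most $-\frac1{50}$. ∎

## 5. Proof of Theorem 1

Rescale $(t,x)$ so that the viscosity is $1$ and the time interval is $[0,T/\nu]$. Take $J=[v_*/2,2v_*]$. Fix a small $\delta$, then $\varepsilon_0\ll\delta^2$, then a small $r\in(0,\varepsilon_0)$. Constants $C$ do not depend on $r$ or $\nu$. The symbol $o(1)$ refers to $\nu\to0$ with $r$ fixed.

### Step 1. A finite family of configurations

A *configuration* is an ordered list of fronts, each with a family $i_j\in\{1,2\}$ and a size $b_j\ne0$. Its states are generated from $U_*$ on the left by following the wave curves, with $u_{j-1}-u_j=b_j$. A front is a shock if $b_j>0$ and a rarefaction if $b_j<0$.

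Two fronts *approach* if a 2-front lies to the left of a 1-front, or if they have the same family and at least one is a shock. Let $\mathcal V=\sum|b_j|$, and let $\mathcal I$ be the sum of $|b_jb_l|$ over approaching pairs.

Approximate $U^0$ within $r$ in $L^1$ by a step function with finitely many jumps, variation at most $\varepsilon_0$, and value $U_*$ near $\pm\infty$. Solve its Riemann problems and cut the rarefactions into pieces of size at most $r$. This is the initial configuration.

A *move* acts on an adjacent approaching pair $b',b''$. Put $m=|b'b''|$, and let $r'>0$ be a threshold to be fixed below.

* If the families agree and $m\le r'$, *merge* the pair into one front of size $b'+b''$. Delete it if this size is zero.
* Otherwise replace the pair by the solution of its Riemann problem. *Split* any outgoing rarefaction with $|b|>2r$ into $\lceil|b|/r\rceil$ equal fronts.

By the interaction estimate, for each family and each type (shock or rarefaction),
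$$\text{total outgoing size}\le\text{total incoming size}+Cm.\tag{24}$$
Hence $\Delta\mathcal V\le Cm$ and $\Delta\mathcal I\le-m+Cm\mathcal V$. By induction,
$$\mathcal V\le C\varepsilon_0,\qquad \Delta\mathcal I\le-m/2.$$
All rarefaction fronts have size at most $2r$.

An approaching pair contains at most one rarefaction of each family. So, for $C$ large, the quantity
$$\#\{\text{fronts}\}+\frac4r\sum_{\rm rar}(|b_j|-r)_++\frac Cr\,\mathcal I$$
never increases. It drops by at least $1$ at each merger or splitting. The numbers of fronts, mergers and splittings are therefore bounded by an integer $N=N(r)$ **independent of $r'$**.

There are at most $C/r'$ other same-family moves. Every remaining move lowers the number of pairs with a 2-front to the left of a 1-front, and this number is at most $N^2$. Thus any sequence of moves has length at most some $\bar l(r,r')$, and only finitely many configurations can occur.

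For each front, let $\epsilon_j$ be the pressure behind it minus the pressure ahead of it, and let $\sigma_j=[p]/[u]$. For a shock, $y_j$ is its viscous profile. For a rarefaction, $\epsilon_j<0$, $\sigma_j$ is a mean of the characteristic speeds across the front, and we take
$$y_j(x)=\tfrac12\big(1+\tanh(\operatorname{sgn}(\sigma_j)\,rx)\big).$$
In each family, the sum of the signed $\epsilon_j$ over the interacting fronts changes by $O(m)$ in any move. In particular, (24) also holds for the sizes $|\epsilon_j|$.

A move that is not a merger leaves the other fronts unchanged. A merger preserves their velocities but changes the pressures to its right by at most $C_Nr'$. Let $\Delta_j$ be the resulting change in the pressure jump of front $j$, where the merged front is compared with the pair it replaces.

The function $\epsilon_jy_j\in L^\infty$ depends continuously on the left state and on $b_j$, including at $b_j=0$. By uniform continuity we can fix $r'$ so small that, at every merger,
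$$\sum|\Delta_j|+\sum_{\text{other fronts}}\|\Delta(\epsilon_jy_j)\|_{L^\infty}\le r/N.\tag{25}$$

### Step 2. The comparison function

Summing over all fronts, define
$$\bar p=p(v_*)+z(\nu x)-\sum\epsilon_j\big(y_j-y_j(-\infty)\big),\qquad \bar h=u_*-\sum\frac{\epsilon_j}{\sigma_j}\big(y_j-y_j(-\infty)\big),$$
$$a=1+\frac1\delta\Big(C_0\mathcal I+\sum_{\rm sh}\epsilon_jy_j\Big),$$
where $C_0$ is large compared with the constants in the interaction estimate.

Initially $z=0$. At a merger we subtract $\sum\Delta_j\Theta(\cdot-\nu x_j)$ from $z$. Here $\Theta$ is a fixed smooth function rising from $0$ to $1$ on $[0,1]$, and the $x_j$ are the positions just after the merger. This keeps both far fields equal to $U_*$. By (25),
$$\|z\|_{C^2}+\|z'\|_{W^{1,1}}\le Cr.$$
Rarefaction fronts travel with speed $\sigma_j$, and shocks travel according to (21). Between moves the pattern has the form (19), with $\pi_t\le0$.

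Put $L_l=\nu^{-1/2}(8N)^{\bar l-l}$. Initially, place the fronts from each jump next to its rescaled position, with spacing $2L_0$. After $l$ moves, let the fronts travel until some gap equals $L_l$. The corresponding pair is approaching: by (22) and the ordering of rarefaction speeds, the gap between adjacent non-approaching fronts increases.

Perform the move on one such pair, located at $x'<x''$. Place the outgoing 1-fronts in $[x'-L_l/2,\,x'-L_l/4]$ and the outgoing 2-fronts in $[x''+L_l/4,\,x''+L_l/2]$, with spacing $2L_{l+1}$. All gaps now exceed $L_{l+1}$. The construction thus continues up to time $T/\nu$, and all gaps stay at least $\nu^{-1/2}$.

### Step 3. Between moves

Let the intervals $I_j$ be bounded by the midpoints between consecutive fronts. Only finitely many profiles occur, so their tails outside $I_j$ are smaller than any power of $\nu$.

We have $\Xi\asymp\sum|\epsilon_jy_j'|$ and
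$$R_1=\sum\epsilon_jy_j'\Big(\frac{\sigma_j}{p'(\bar v)}+\frac1{\sigma_j}\Big)-K(\bar v)_{xx},\qquad R_2=\nu z'(\nu x).$$
Each bracket is $O(\varepsilon_0)$. It follows that
$$|R_1|+|\bar v_{xx}|+\bar v_x^2\le C\varepsilon_0\Xi+Cr\nu^2.$$
Thus (H1)–(H3) hold with $\theta=Cr\nu^2$ when $\nu$ is small.

We claim that $\|R_1\|_{L^1}\le Cr+o(1)$. Write $K(\bar v)=\mathcal K(\bar p)$. The terms containing a derivative of $z$, or a product $y_j'y_l'$ with $j\ne l$, are $o(1)$ in $L^1$. What remains is $\sum A_j(\bar p)$, where
$$A_j(\bar p)=\epsilon_jy_j'\Big(\frac{\sigma_j}{p'(\bar v)}+\frac1{\sigma_j}\Big)+\mathcal K'(\bar p)\epsilon_jy_j''-\mathcal K''(\bar p)(\epsilon_jy_j')^2.$$
On $I_j$, the pressure $\bar p$ differs by $O(r)+o(1)$ from the pressure $p_j$ of the isolated profile. For a shock, $A_j(p_j)=0$. For a rarefaction, $|A_j(p_j)|\le Cr|\epsilon_jy_j'|$. Since $|A_j(\bar p)-A_j(p_j)|\le C|\bar p-p_j||\epsilon_jy_j'|$, the claim follows.

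As long as $\nu E\le1$, we have $\theta(1+E^2)\le Cr\le c_\delta$. Since $\|R_2\|_{L^2}\le Cr\nu^{1/2}$, (23) gives
$$E'+c\,\mathcal G\le Cr+o(1).\tag{26}$$

### Step 4. Across a move

Let $\omega$ denote a quantity equal to $r/N+o(1)$ at a merger and to $o(1)$ at any other move. The sum of the $\omega$ over all moves is at most $r+o(1)$. Fronts are displaced by at most $2L_0=o(1/\nu)$. Together with (25), this gives
$$\nu\|\Delta\bar U\|_{L^1}+\nu^{1/2}\|\Delta\bar U\|_{L^2}\le C\omega.\tag{27}$$

Entropy may be concentrated at the interaction point, so we also need sign information. Each outgoing front lies at least $\nu^{-1/2}/4$ ahead of every incoming front of its family. For such a pair, $y^{\rm out}\le y^{\rm in}+o(1)$ uniformly in $x$.

By (24) and (25), each of $\sum_{\rm sh}\epsilon_jy_j$ and $\sum_{\rm rar}|\epsilon_j|y_j$ therefore increases pointwise by at most $Cm+\omega$. Moreover,
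$$\delta a+\bar p=\delta+p(v_*)+z+C_0\mathcal I+\sum_{i_j=1}\epsilon_j+\sum_{\rm rar}|\epsilon_j|y_j.$$
Since $\Delta\mathcal I\le-m/2$, the choice of $C_0$ yields
$$\delta\Delta a\le C\omega,\qquad \delta\Delta a+\Delta\bar p\le C\omega.\tag{28}$$

Let $\eta$ denote the value before the move. By (5) and the first inequality in (4),
$$\Delta(a\eta)\le\big(\Delta a+C_1(\Delta\bar p)_+\big)\eta+C|\Delta\bar U|\eta^{1/2}+C|\Delta\bar U|^2,$$
where $C_1$ is independent of $\delta$. We may assume $C_1\delta\le1$. Then (28) bounds the bracket by $C\omega$, where $C$ now depends on the fixed $\delta$. By (27), $\nu\Delta E\le C\omega$ as long as $\nu E\le1$.

By (3) and (6), $\nu E(0)\le Cr+o(1)$. Add the estimates for the moves to the integral of (26). For $r$ small, depending on $T$, the condition $\nu E\le1$ is never violated, and
$$\sup_t\nu E+\nu\int_0^{T/\nu}\mathcal G\,dt\le C_Tr+o(1).\tag{29}$$

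### Step 5. The limit

Let $r=r(\nu)\to0$ so slowly that the accumulated $o(1)$ terms are at most $r$. Let $\bar U^\nu$ be the comparison function in the original variables. Its total variation is at most $C\varepsilon_0$.

By (21), $|\dot X_j|\le C\big(\sqrt r+r^{-1/2}(Z_j^2+|Z_j|^n)\big)$. So (20), Step 3 and (29) show that, between moves,
$$\bar v^\nu_t-\bar h^\nu_x=\nu K(\bar v^\nu)_{xx}+r_1,\qquad \bar h^\nu_t+\bar p^\nu_x=r_2,\qquad \|(r_1,r_2)\|_{L^1([0,T]\times\mathbb R)}\le C_T\sqrt r.$$
By (27), the jumps at the moves have total $L^1$ norm at most $Cr$. Also $\|\nu K(\bar v^\nu)_{xx}\|_{L^1_x}\le C$. Hence
$$\|\bar U^\nu(t)-\bar U^\nu(t')\|_{L^1}\le C|t-t'|+C_T\sqrt r.$$

By Helly's theorem, a subsequence converges in $L^1_{\rm loc}$, uniformly in $t$. The limit is an $L^1$-Lipschitz weak solution of the Euler system with datum $U^0$ and variation at most $C\varepsilon_0$. It satisfies the entropy inequality because, omitting the superscript $\nu$,
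$$\big(Q(\bar v)+\tfrac12\bar h^2\big)_t+\big(\bar p\bar h+\nu\bar pK(\bar v)_x\big)_x=\nu p'(\bar v)\kappa(\bar v)\bar v_x^2-\bar pr_1+\bar hr_2$$
between moves, and $p'<0$. By [BG] the limit is $U$, so the whole family converges. Now (29) and (6) give the asserted convergence of $(v^\nu,h^\nu)$.

It remains to treat $u^\nu$. By (29), the set where $v^\nu$ is outside the middle range has measure tending to $0$. On its complement, in rescaled variables, $|u-h|\le C(|g_x|+|\bar v_x|)$. The integral of $|u^\nu-h^\nu|^2$ over this complement is therefore at most
$$C\nu^2\int_0^{T/\nu}(D+1)\,dt\le C_T\nu.$$
So $u^\nu\to u$ locally in measure. The energy $\int\eta(U^\nu|U_*)\,dx$ is nonincreasing, so $u^\nu-u_*$ is bounded in $L^\infty_tL^2_x$. Hence $u^\nu\to u$ in $L^1_{\rm loc}$. ∎

## 6. Proof of Theorem 2

Take $v_*=v_m$ and $J=[\frac12\min J_0,\,2\max J_0]$. Fix $\delta$ as in Proposition 6, and then $\varepsilon_0,\ell\ll\delta^2$. These choices depend only on $\gamma,\mu,J_0$. Only the initial separation $L$ of the comparison waves will depend on the solution.

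### Step 1. The entropy bound

If the $i$-wave is a shock, let $(v_i,u_i)$ be its profile. Start it at $(-1)^iL$ and move it according to (21).

If it is a rarefaction, use the smooth Euler solution $(v_i,u_i)$ of [MN2]. Its characteristic speed $\lambda_i=(-1)^i\sqrt{-p'(v_i)}$ solves the inviscid Burgers equation. The datum $\lambda_i^0$ is the increasing affine function of $\tanh(\ell(x-(-1)^iL))$ with the required limits. This solution converges uniformly to the centered fan as $t\to\infty$. Along characteristics,
$$\partial_x\lambda_i=\frac{(\lambda_i^0)'}{1+t(\lambda_i^0)'},\qquad \partial_x^2\lambda_i=\frac{(\lambda_i^0)''}{(1+t(\lambda_i^0)')^3}.$$
Therefore
$$v_{i,t}\asymp|v_{i,x}|\le\frac C{1+t},\qquad |v_{i,xx}|+v_{i,x}^2\le C\ell\,v_{i,t},\qquad \int\big(|v_{i,xx}|+v_{i,x}^2\big)\le\frac C{1+t}.\tag{30}$$

In (19) take $a_0=1$ and
$$\pi=p(v_m)+\sum_{\rm rar}\big(p(v_i)-p(v_m)\big),\qquad \varpi=u_m+\sum_{\rm rar}(u_i-u_m).$$
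Then $\pi_t\le0$, $R_2=0$ and $\Xi\asymp|v_{1,x}|+|v_{2,x}|$.

Below, $c_*$ and $C_*$ may depend on the waves and on the initial datum, but not on $L$. By (22), on the half-line $(-1)^ix\le0$ the function $v_i-v_m$ and its first two derivatives are bounded by $C_*e^{-c_*(L+t+|x|)}$.

If a shock is present, then $\bar p$ is within $\varepsilon_0$ of $p(J_0)$ for all positions, so $\bar v\in J$. For two rarefactions, $\bar v\in J$ once $L$ is large. In all cases,
$$R_1=-\sum_{\rm rar}K(v_i)_{xx}+O\big(C_*e^{-c_*(L+t+|x|)}\big).$$
So for large $L$, (H1)–(H3) hold with the half-lines as intervals and $\theta=C_*e^{-c_*(L+t)}$. Also $\|R_1\|_{L^1}\le C_*/(1+t)$.

Since $\|\hat f\|_{L^\infty}\le C(ED)^{1/4}$, (23) and Young's inequality give
$$E'+c\,\mathcal G\le C_*(1+t)^{-4/3}(1+E)$$
as long as $\theta(1+E^2)\le c_\delta$. By (6), $E(0)\le C_*L$, so Gronwall's inequality gives $E\le C_*L$. For $L$ large, the condition on $\theta$ is therefore never violated. Fix such an $L$. We have proved
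$$\sup_tE<\infty,\qquad \mathcal J:=\mathcal G+(1+t)^{-4/3}\in L^1(0,\infty).\tag{31}$$

From now on, constants may depend on $L$ and on the solution, and $\|\cdot\|$ is the $L^2(\mathbb R)$ norm. By (31), the $Z_i$ and $\dot X_i$ are bounded, and $\dot X_i^2\le C\mathcal J$. Thus $\dot X_i\in L^2(0,\infty)$.

### Step 2. Uniform convergence of $v$

Put $\bar u=u_1+u_2-u_m$ and $\chi=u-\bar u$. Then
$$\chi=\psi+k_x+F_3,\qquad F_3=\Big(K(\bar v)-\sum_{\rm sh}K(v_i)\Big)_x,\tag{32}$$
with $\|F_3\|\le C$ and $\|F_3\|_{L^\infty}\le C/(1+t)$. The equations for the waves give
$$\phi_t-\chi_x=F_1,\qquad \chi_t+w_x=\big(\kappa(v)\chi_x+(\kappa(v)-\kappa(\bar v))\bar u_x\big)_x+F_2.\tag{33}$$
By (30) and the separation of the waves,
$$|F_1|+|F_2|\le C\sum_{\rm sh}|\dot X_iy_i'|+F_0,\qquad \|F_0\|_{L^1}+\|F_0\|\le \frac C{1+t}.$$

Call a time *moderate* if $\|\phi\|_{L^\infty}\le j_0/2$. At such times $v$ is in the middle range. So (31) and (32) give $\|\phi\|\le C$ and
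$$\|\phi_x\|^2+\|w_x\|^2+\|k_x\|^2+\int\Xi\phi^2+\sum_{\rm sh}\langle\chi^2\rangle_i\le C\mathcal J.$$
For $\mathcal E=\int(q+\frac12\chi^2)$, (33) yields
$$\mathcal E'=\int\Big[-\kappa(v)\chi_x^2-(\kappa(v)-\kappa(\bar v))\bar u_x\chi_x-P\bar v_t-wF_1+\chi F_2\Big].$$
We have $|\bar u_x|+|\bar u_{xx}|+|\bar v_t|\le C\Xi$. The terms involving $F_0$ are estimated using $\|\chi\|_{L^\infty}^2\le\|\chi\|\|\chi_x\|$ and the same inequality for $\phi$. At moderate times we obtain
$$\mathcal E'+c\|\chi_x\|^2\le C\mathcal J(1+\mathcal E).\tag{34}$$

Given a small $\vartheta>0$, choose $t_0$ with $\mathcal J(t_0)+\int_{t_0}^\infty\mathcal J\le\vartheta^2$. Then $\|\hat f(t_0)\|_{L^\infty}\le C\vartheta^{1/2}$, so $\|\phi(t_0)\|_{L^\infty}<j_0/2$. By (32), $\mathcal E(t_0)\le C$.

On the maximal interval of moderate times starting at $t_0$, (34), (32) and (33) give
$$\sup_t\big(\|\chi\|+\|\phi_x\|\big)+\int\big(\|\chi_x\|^2+\|\phi_t\|^2\big)dt\le C,$$
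with $C$ independent of $\vartheta$ and $t_0$. As in [JWX, §4], we now follow a high power of $\phi$. We have $\int\phi^6(t_0)\,dx\le C\vartheta^2$ and
$$\Big|\frac d{dt}\int\phi^6\Big|\le6\|\phi\|_{L^\infty}^4\|\phi\|\|\phi_t\|\le C\|\phi_x\|\|\phi_t\|.$$
Hence $\int\phi^6\le C\vartheta$ on the whole interval, and
$$\|\phi\|_{L^\infty}^4\le4\|\phi\|_{L^6}^3\|\phi_x\|\le C\vartheta^{1/2}.$$
For small $\vartheta$ the interval is therefore $[t_0,\infty)$. Since $\vartheta$ is arbitrary, $\|\phi(t)\|_{L^\infty}\to0$.

### Step 3. The velocity and the shifts

For $t\ge t_0$, multiply the second equation of (33) by $-\chi_{xx}$. Since $\|v_x\|\le C$, we have $\|v_x\chi_x\|^2\le C\|\chi_x\|\|\chi_{xx}\|$. Therefore
$$\frac d{dt}\|\chi_x\|^2+c\|\chi_{xx}\|^2\le C(\mathcal J+\|\chi_x\|^2)\in L^1(t_0,\infty).$$
As $\|\chi_x\|^2$ is integrable, it tends to $0$. Hence $\|\chi\|_{L^\infty}\to0$.

Also $\bar v-(v_1+v_2-v_m)\to0$ uniformly, and the smooth rarefactions converge uniformly to the fans. This proves the asserted limit.

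Finally, $F_1=\bar u_x-\bar v_t$ satisfies $\|F_{1,x}\|^2\le C\mathcal J$. So
$$\frac d{dt}\|\phi_x\|^2\le C(\mathcal J+\|\chi_{xx}\|^2)\in L^1(t_0,\infty),$$
and $\|\phi_x\|\to0$. By (32), $\langle\eta\rangle_i\to0$. Thus $Z_i\to0$ and $\dot X_i\to0$. ∎
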